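\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\bw}{\boldsymbol\omega}
\newcommand{\sfl}{\mathrm{sf}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Gravitational instantons as limits]{Gravitational instantons as limits of K3 surfaces and of ALH spaces}
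\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which gravitational instantons are limits of hyperk\"ahler metrics on the K3 surface. They are the ALE spaces with $b_2\le19$, the ALF spaces with $b_2\le 18$, and all ALG, ALG$^*$, ALH and ALH$^*$ spaces. We also show that a gravitational instanton which is not ALE is a limit of ALH spaces unless it is ALF with $b_2\ge9$. The constructions rest on a perturbation theorem whose constants depend on neither the diameter nor the volume.
\end{abstract}

\maketitle

\section{Introduction}

Two definitions are needed to state the problem.

\begin{definition}
A \emph{hyperk\"ahler triple} on a connected $4$-manifold is a triple $\bw=(\omega_1,\omega_2,\omega_3)$ of closed $2$-forms with $\omega_i\wedge\omega_j=2\delta_{ij}\dvol$ for some volume form. It determines a Ricci-flat metric. We call $(X,\bw)$ a \emph{gravitational instanton} if $X$ is non-compact and the metric is complete and non-flat with $\Rm\in L^2$.
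\end{definition}

\begin{definition}
A complete hyperk\"ahler manifold $(X,\bw)$ is a \emph{limit} of a class of hyperk\"ahler manifolds if there are members $(M_j,\bw_j)$ of the class, open sets $U_j$ exhausting $X$, and embeddings $\Phi_j:U_j\to M_j$ such that $\Phi_j^*\bw_j\to\bw$ in $C^\infty_{\mathrm{loc}}$.
\end{definition}

No scale is fixed on $M_j$, so the non-compact limits of K3 surfaces are their bubbles. A limit of limits is again a limit.

By Sun--Zhang \cite{SZ}, every gravitational instanton is of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$. The Gauss--Bonnet formula fixes the $L^2$ norm of the curvature of a hyperk\"ahler K3 surface, so each non-flat bubble is a gravitational instanton. We answer the converse question: which gravitational instantons are bubbles?

\subsection{Limits of the K3 surface}
Bubbles of each type are known. For ALE spaces see \cite{Kob,LS,DonK}. Foscolo \cite{Fos} obtained the ALF-$A_k$ spaces with $k\le15$ and the ALF-$D_k$ spaces with $k\le16$. Chen--Chen \cite{CCIII} obtained the ALH spaces, and Hein--Sun--Viaclovsky--Zhang \cite{HSVZ} the ALH$^*$ spaces of Tian--Yau. Chen--Viaclovsky--Zhang obtained the isotrivial ALG spaces in \cite{CVZ1}, and the ALG$^*$ spaces and the ALG spaces of order $2$ in \cite{CVZ}. The complete list is as follows.

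\begin{theorem}\label{t:K3}
Let $X$ be a gravitational instanton.
\begin{enumerate}
\item If $X$ is ALE, it is a limit of K3 surfaces if and only if $b_2(X)\le19$.
\item If $X$ is ALF, it is a limit of K3 surfaces if and only if $b_2(X)\le18$.
\item If $X$ is of any other type, it is a limit of K3 surfaces.
\end{enumerate}
\end{theorem}

To our knowledge, three parts of this statement were open. The first is that the ALF spaces of types $A_{16}$, $A_{17}$, $A_{18}$, $D_{17}$ and $D_{18}$ occur. The second is that those of types $A_{19}$ and $D_{19}$ do not, although they are diffeomorphic to ALE spaces which do. The third is that ALG spaces of order less than $2$ occur. These are the generic ALG spaces when the cone angle exceeds $\pi$ \cite{CV}, and the gluing in \cite{CVZ} needs order $2$ to control its error. We include the remaining cases, since our method gives each in a few lines.

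Ozuch \cite{Oz} recently proved that a complete Ricci-flat $4$-manifold with finite $b_2$ has $\Rm\in L^2$. With his theorem, which we use nowhere else, the answer needs no hypothesis at infinity.

\begin{corollary}\label{c:K3}
A complete non-compact hyperk\"ahler $4$-manifold is a limit of K3 surfaces if and only if either $b_2\le18$, or $b_2=19$ and the volume growth is Euclidean.
\end{corollary}

\subsection{Limits of ALH gravitational instantons}
One can also ask how gravitational instantons degenerate into one another. Sakai's diagram of degenerations of rational surfaces \cite{Sak} has the surfaces with a smooth anticanonical curve at the top. This suggests that ALH spaces should play the same role among the metrics.

Some particular degenerations are known. The constructions of Biquard--Minerbe \cite{BM} and Salm \cite{Salm} produce gravitational instantons with small ALE, Taub--NUT or Atiyah--Hitchin regions. Lin--Takahashi \cite{LT} studied collapsing ALH$^*$ spaces, and Fredrickson--Yae \cite{FY} a degeneration from ALG-$D_4$ to ALE-$D_4$. We prove the following.

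\begin{theorem}\label{t:ALH}
Every ALG, ALG$^*$ or ALH$^*$ gravitational instanton is a limit of ALH gravitational instantons. An ALF gravitational instanton is such a limit if and only if $b_2\le8$.
\end{theorem}

Both theorems and the corollary are proved in Section~\ref{s:proofs}.

\subsection{Closing up an end}
The strategy comes from \cite{CVZ}. There a given gravitational instanton is made part of a K3 surface, by means of a neck which changes the type of its end, and the period theory of K3 surfaces is then applied. We close up every admissible instanton in this way (Section~\ref{s:blocks}), and use period theory to exclude the others.

Two changes make this possible. First, we compare an ALG end with its own semi-flat metric rather than with the flat model, so the slowly decaying terms are never cut off. Second, we replace weighted analysis by a single unweighted statement, Theorem~\ref{t:perturb}, which applies to compact and non-compact manifolds alike. It combines Donaldson's equation for triples \cite{Don} with the operator of Donaldson--Sullivan \cite{DS} from self-dual to anti-self-dual forms. Joyce's theorem for $G_2$-structures \cite[Theorem 11.6.1]{Joy} is an earlier perturbation result with similarly local hypotheses.

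\section{The model geometries}\label{s:models}

We write $\Omega=\omega_2+i\omega_3$, and $r$ for the distance from a base point. A tensor is $O(r^{-q})$ if its $k$-th covariant derivative is bounded by $C_kr^{-q-k}$ for every $k$. It is \emph{rapid} if this holds for every $q$. Our statements are invariant under scaling and orthogonal changes of the triple, and we make such changes freely.

\subsection{Gibbons--Hawking triples}
Let $N$ be an open subset of a quotient of $\R^3$ by translations, and put $w=x_1+ix_2$. Let $V>0$ be harmonic on $N$, and let $\Theta$ be a connection on a principal $\R/\Z$-bundle over $N$ with $d\Theta=-{*dV}$. Then
\begin{equation}\label{e:GH}
\omega_1=\Theta\wedge dx_3+V\,dx_1\wedge dx_2,\qquad \Omega=dw\wedge(\Theta+iV\,dx_3)
\end{equation}
is a hyperk\"ahler triple, with metric $V|dx|^2+V^{-1}\Theta^2$. Multiplying it by a constant $T$ gives the triple of $(V/T,\Theta)$ in the coordinates $y=Tx$. Replacing $(V,\Theta)$ by $(V+v,\Theta+\zeta)$, where $d\zeta=-{*dv}$, adds a closed triple $\sigma(v,\zeta)$. This triple is pulled back from $N$ and is linear in $(v,\zeta)$.

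Suppose that $x\mapsto-x$ acts freely on $N$ and preserves $V$. An involution which covers it and sends $\Theta$ to $-\Theta$ preserves \eqref{e:GH}. We call the quotient a \emph{twisted} Gibbons--Hawking space. The underlying circle bundles over $N/{\pm}$ are classified by an Euler class in $H^2(N/{\pm};\widetilde\Z)$, where $\widetilde\Z$ is the orientation system of $N/{\pm}$. Every closed twisted form representing the real Euler class is the curvature of a connection.

\subsection{Semi-flat triples}
Consider a torus bundle over a Riemann surface, with local fiber coordinates $\xi_1,\xi_2\in\R/\Z$ and transition maps in $SL_2(\Z)$. \emph{Period data} $\alpha$ consist of local nowhere vanishing holomorphic $1$-forms $\alpha_1,\alpha_2$ on the base, such that $\tau=\alpha_2/\alpha_1$ has positive imaginary part and $\sum\alpha_j\wedge d\xi_j$ is globally defined. The semi-flat triple $\bw^{\sfl}[\alpha]$ of \cite{GSVY}, with fibers of area $1$, is
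\begin{equation}\label{e:sf}
\omega_1=d\xi_1\wedge d\xi_2+\tfrac i2(\Ima\tau)\,\alpha_1\wedge\bar\alpha_1,\qquad
\Omega=\alpha_1\wedge d\xi_1+\alpha_2\wedge d\xi_2 .
\end{equation}
In a local coordinate with $\alpha_1=dw$, this is \eqref{e:GH} with
\begin{equation}\label{e:sfGH}
x_3=\xi_2,\qquad V=\Ima\tau,\qquad \Theta=d\xi_1+(\Rea\tau)\,dx_3 .
\end{equation}
If $f$ is a nowhere vanishing holomorphic function on the base, then $f\alpha$ are period data on the same bundle.

An elliptic fibration with a holomorphic symplectic form has period data over its regular values, obtained by integrating over loops in the fibers. We recall Kodaira's normal form; see \cite{Hein}. Near a fiber of type $\mathrm I_n$,
\begin{equation}\label{e:Kod}
\alpha_1=dw,\qquad \tau=\frac n{2\pi i}\log w+h(w),
\end{equation}
with $h$ holomorphic at $0$. Near a fiber of type $\mathrm I_b^*$, $b\ge1$, the same holds on the double cover of the base, with $n=2b$ and $h$ even. In that case \eqref{e:sf} is a twisted Gibbons--Hawking triple.

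\subsection{The six types of ends}
The next theorem collects what we use from the classification. The division into types and part (d) are from \cite{SZ}. Part (a) is from \cite{Kr}, part (b) from \cite{Min,CCII}, part (c) from \cite{CCIII}, and part (e) from \cite{CCI,CCIII,CV}.

\begin{theorem}\label{t:ends}
After scaling and rotating its triple, a gravitational instanton $X$ satisfies one of the following.
\begin{itemize}
\item[(a)] \emph{ALE.} The triple differs by $O(r^{-4})$ from the flat triple on $\C^2/\Gamma$, where $\Gamma\subset SU(2)$. The lattice $H_2(X;\Z)$ is the negative definite root lattice of $\Gamma$.
\item[(b)] \emph{ALF.} The triple differs by $O(r^{-3})$ from \eqref{e:GH} with $V=1+m/(4\pi|x|)$. In type $A_k$, the \emph{charge} $m$ is $k+1$. In type $D_k$, it is $2k-4$ and the model is twisted. Both types exist for all $k\ge0$. They have $b_2=k$ and negative definite intersection form.
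\item[(c)] \emph{ALH.} The triple differs by a rapid term from a flat triple on $\R_+\times\TT^3$. The manifold is the complement of a smooth fiber in a rational elliptic surface.
\item[(d)] \emph{ALH$^*$.} The triple differs by a rapid term from \eqref{e:GH} over $\TT^2\times\R_+$ with $V=bx_3/A$. Here $b$ is a positive integer and $A$ is the area of $\TT^2$.
\item[(e)] \emph{ALG or ALG$^*$.} We have $X=S\setminus D$, where $u:S\to\mathbb P^1$ is a rational elliptic surface, $D=u^{-1}(\infty)$, and $\operatorname{div}\Omega=-D$. In the ALG case, $D$ has nontrivial finite monodromy and $|u|\asymp r^{1/\beta}$, where $2\pi\beta\in(0,2\pi)$ is the cone angle. In the ALG$^*$ case, $D$ has type $\mathrm I_\nu^*$ with $\nu\ge1$, and $|u|\asymp r^2/\log r$. In both cases $\Rm=O(r^{-2})$, and $u$ is asymptotic to the torus fibration of the model. In particular
\begin{equation}\label{e:u}
|du|\asymp|u|/r,\qquad|\nabla^ku|\le C_k|u|/r^k,
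\end{equation}
and over each disc $|u-u_0|<|u_0|/2$ with $|u_0|$ large, the first homology of the fibers has a continuous basis of loops of length at most $C\log r$.
\end{itemize}
Only the ALH spaces have linear volume growth.
\end{theorem}

In cases (a)--(d), radial integration from infinity writes the difference from the model as $d\eta$. Here $\eta$ is $O(r^{-3})$ in (a), $O(r^{-2})$ in (b), and rapid in (c) and (d).

In case (e), Kodaira's normal forms give, as $u\to\infty$,
\begin{align}
\alpha_j&=\big(c_j+O(|u|^{-\delta})\big)\,d(u^\beta)&&\text{(ALG)},\label{e:perALG}\\
\alpha_1&=u^{-1/2}k(1/u)\,du,\quad \tau=\frac\nu{2\pi i}\log\frac1u+h(1/u)&&\text{(ALG$^*$)}.\label{e:perstar}
\end{align}
Here $\delta>0$, $\Ima(c_2/c_1)>0$, and $k,h$ are holomorphic at $0$ with $k(0)\ne0$. The monodromy does not have $1$ as an eigenvalue.

Semi-flat asymptotics for these spaces go back to Hein \cite{Hein}. We need the following form of them.

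\begin{lemma}\label{l:sf}
Let $X$ be ALG or ALG$^*$, scaled so that its fibers have area $1$, and let $\alpha$ be its period data. The end of $X$ can be identified with the semi-flat manifold of $\alpha$ so that $\bw-\bw^{\sfl}[\alpha]=d\eta$ with $\eta$ rapid.
\end{lemma}

\begin{proof}
Work over a disc as in (e), and define real vector fields by $\iota_{Y_j}\Omega=-\alpha_j$. They are tangent to the fibers and generate a free holomorphic action of $\R^2/\Z^2$ preserving $\Omega$. Write $\alpha_j=a_j(u)\,du$. The bound on the loops gives $|a_j|\le Cr\log r/|u|$. By Cauchy's estimates and \eqref{e:u},
\[
|\nabla^kY_j|\le C_kr^{-k}\log r .
\]
So the flows $\phi^j_t$, $0\le t\le1$, have bounded derivatives of every order. Since $\omega_1$ is parallel, induction on $p$ gives
\[
|\nabla^kL_{Y_j}^p\omega_1|\le C_{k,p}\,r^{-k-p}(\log r)^p .
\]
Let $P_j$ be the average over the flow of $Y_j$. By Fourier series,
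\[
(1-P_j)\omega_1=\int_0^1b_p(t)\,(\phi_t^j)^*L^p_{Y_j}\omega_1\,dt
\]
for a bounded function $b_p$ depending only on $p$. Hence $\widehat\omega=P_1P_2\omega_1$ differs from $\omega_1$ by a rapid form. It does not depend on the basis of loops, so it is a K\"ahler form on the whole end. Also $\widehat\omega(Y_1,Y_2)=1$.

By invariance, the forms $d\xi_1=-\iota_{Y_2}\widehat\omega$ and $d\xi_2=\iota_{Y_1}\widehat\omega$ are closed. Their common kernel is the orthogonal complement of the fibers, so its leaves are complex curves. The holonomy of this foliation around infinity is an affine map of the torus. Its linear part is the monodromy, so it has a fixed point. We take the corresponding leaf as the zero section.

The form $\Omega-\sum\alpha_j\wedge d\xi_j$ is annihilated by $Y_1,Y_2$ and vanishes on the leaves, so it is zero. The form $\widehat\omega-d\xi_1\wedge d\xi_2$ is pulled back from the base. Since $\widehat\omega^2-\frac12\Omega\wedge\bar\Omega$ is rapid, this base form agrees with the one in \eqref{e:sf} up to a rapid term. Thus $\bw-\bw^{\sfl}[\alpha]$ is closed and rapid. The radial flow distorts norms at most polynomially, so radial integration gives a rapid primitive.
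\end{proof}

\begin{remark}\label{r:iso}
For every flat ALG model, Hein \cite{Hein} constructed an ALG space asymptotic to it whose fibration is isotrivial. Its period data are exactly $(c_1,c_2)\,dW$ for a flat coordinate $W$ on the cone. By Lemma~\ref{l:sf}, its triple differs from the flat one by $d\eta$ with $\eta$ rapid.
\end{remark}

\section{Building blocks and approximate triples}\label{s:blocks}

From now on $T\to\infty$ is a parameter and $\lambda=e^{-T}$. Constants do not depend on $T$. A quantity is \emph{negligible} if it and each of its derivatives are bounded by $C_qT^{-q}$ for all $q$.

If two closed triples on a collar satisfy $\bw'-\bw''=d\eta$, we \emph{join} them by $\bw''+d(\chi\eta)$, where $\chi$ is a cut-off function. If $\eta$ is negligible, we call the collar negligible.

\subsection{ALF regions}
The first block follows Foscolo \cite{Fos}.

\begin{lemma}\label{l:ALF}
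Consider a Gibbons--Hawking triple over $0<|x|<c$ with
\[
V=T'+\frac m{4\pi|x|}+v,\qquad T'\asymp T,
\]
where $v$ is harmonic on the ball, $v(0)=0$ and $|v|\le C$. Let $Y$ be an ALF space of charge $m$, normalized as in Theorem~\ref{t:ends}. If $Y$ has type $D$, assume that the triple is twisted.

Then $\bw^Y/T'$ can be joined to this triple on the collar $T^{1/2}\le|y|\le2T^{1/2}$, where $y=T'x$. After multiplication by $T'$, the result differs on the collar from the ALF model by at most $CT^{-3/2}$, and so does each derivative.
\end{lemma}

If $m<0$, only the region $|y|\ge T^{1/2}$ of the Gibbons--Hawking space is used, and $V$ is positive there.

\begin{proof}
The homotopy formula on the ball gives $\zeta$ with $d\zeta=-{*dV}+{*d}\big(m/4\pi|x|\big)=-{*dv}$ and $|\zeta|\le C|x|$. It also gives a primitive of $\sigma(v,\zeta)$ bounded by $C|x|^2$. The formula commutes with $x\mapsto-x$.

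The connection $\Theta-\zeta$ has the curvature of the ALF model, so it is isomorphic to the model connection. In the twisted case this uses $H^2(\mathbb{RP}^2;\widetilde\Z)=\Z$ and $H^1(\mathbb{RP}^2;\widetilde\R)=0$. After multiplication by $T'$, the two triples therefore differ from the model by exact forms whose primitives have sizes $|y|^2T^{-2}$ and $|y|^{-2}$. Both are at most $CT^{-1}$ on the collar, and each derivative gains a factor $T^{-1/2}$.
\end{proof}

\subsection{Caps for singular fibers}
The next block is the Ooguri--Vafa cap \cite{OV,GW,CVZ1}, with its charge concentrated at two points.

\begin{proposition}\label{p:cap}
Consider period data
\begin{equation}\label{e:capdata}
\alpha_1=dw,\qquad\tau=\frac n{2\pi i}\log w+iT'+H(w),\qquad T'\asymp T,
\end{equation}
where $n\ge1$, and $H$ is holomorphic on $|w|<4T$ with $|H|\le C$. Let $Y_1,Y_2$ be ALF spaces whose charges satisfy $m_1+m_2=n$. Assume one of the following.
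\begin{itemize}
\item[(A)] Both have type $A$. We allow $m_2=0$, in which case $Y_2$ is omitted.
\item[(D)] Both have type $D$, $H$ is even, and the semi-flat triple is twisted.
\end{itemize}
Then the semi-flat triple can be joined, on a negligible collar over $T\le|w|\le2T$, to a compact cap. The cap consists of a Gibbons--Hawking region with $V\asymp T$, into which $Y_1$ and $Y_2$ are inserted as in Lemma~\ref{l:ALF}.
\end{proposition}

\begin{proof}
Let $G$ be the Green function of $\C\times\R/\Z$ with singularity $1/(4\pi|x|)$, normalized so that $G+\frac1{2\pi}\log|w|$ has mean zero in $x_3$ and decays exponentially in $|w|$. Put $p_1=(0,0)$, $p_2=(0,\frac12)$, and
\[
V=T'+\Ima H+m_1G(x-p_1)+m_2G(x-p_2).
\]
For $|w|\le 3T$ and at distance at least $cT^{-1/2}$ from the poles, $|V-T'|\le CT^{1/2}$. Near each pole, $V$ has the form required by Lemma~\ref{l:ALF}.

Let $N$ be the solid torus $\{|w|\le2T\}$ minus small balls about the poles. The two small spheres generate $H_2(N)$, and $*dV$ has integral periods on them. In case (A) this gives the bundle and the connection $\Theta$.

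In case (D), the points $p_j$ are the only fixed points of $x\mapsto-x$. The boundary of $N/{\pm}$ consists of two projective planes and a Klein bottle. By duality, $H^2(N/{\pm};\widetilde\Z)\cong H_1(N/{\pm},\partial;\Z)$. Join the $j$-th projective plane to the Klein bottle by an arc of multiplicity $m_j/2\in\Z$. With suitable orientations, these arcs define an Euler class whose real image is $[-{*dV}]$. This gives $\Theta$ in case (D).

On the collar, $v=V-\Ima\tau$ is exponentially small and has mean zero in $x_3$. Any closed form $\sigma$ of mean zero satisfies
\begin{equation}\label{e:mean}
\sigma=d\big(\iota_{\partial_3}\partial_3^{-1}\sigma\big),
\end{equation}
and this formula commutes with $x\mapsto-x$. It gives a negligible $\zeta$ of mean zero with $d\zeta=-{*dv}$, and then a negligible primitive of $\sigma(v,\zeta)$.

It remains to identify $\Theta-\zeta$ with the connection \eqref{e:sfGH}. They have the same curvature. The bundles are isomorphic, since $H^2(\TT^2;\Z)$ and the twisted $H^2$ of the Klein bottle are both $\Z$. Up to gauge, the connections differ by $p\,d\arg w+q\,dx_3$ with $p,q$ constant. We remove $q$ by adding a multiple of $dx_3$ to $\Theta$ on the whole cap. In case (D) we have $p=0$, because the difference is odd under $x\mapsto-x$. In case (A), translating the cap by $s$ in $x_3$ changes the holonomy around the $w$-circle by $\pm ns$, and this removes $p$.
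\end{proof}

\subsection{Closing up each type of end}\label{ss:close}
We now attach to a given instanton $X$ a manifold $M_T$ with a closed triple $\bw_T$. In each case $M_T$ contains a region of $X$ on which $\bw_T$ is a constant multiple of $\bw^X$, and these regions exhaust $X$. Either $M_T$ is closed, or it has one end, which is exponentially asymptotic to a flat cylinder. In the second case we call $M_T$ \emph{cylindrical}.

\medskip\noindent
\textbf{(I) $X$ is ALF with $b_2=k\le18$.}
There are elliptic K3 surfaces with singular fibers $\mathrm I_{19}+5\,\mathrm I_1$, and with singular fibers $\mathrm I_{14}^*+4\,\mathrm I_1$ \cite{Shi}. Take the first if $X$ has type $A$, and the second if it has type $D$. Let $\alpha$ be the period data, and use $\bw^{\sfl}[\lambda^{-1}\alpha]$ over the regular values. In the rescaled coordinate, \eqref{e:Kod} becomes \eqref{e:capdata} with $T'=nT/2\pi$ and $H(w)=h(\lambda w)$.

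Cap each $\mathrm I_1$ fiber with one Taub--NUT space. At the remaining fiber take $Y_1=X$. In type $A$, let $Y_2$ have charge $18-k$. In type $D$, let $Y_2$ have type $D_{18-k}$, so that
\[
m_1+m_2=(2k-4)+(32-2k)=28=n .
\]
The resulting $M_T$ is closed.

If $k\le8$, there is a second choice. Take a rational elliptic surface with singular fibers $\mathrm I_9+3\,\mathrm I_1$ or $\mathrm I_4^*+2\,\mathrm I_1$ \cite{MP}, and a $2$-form with a simple pole along a smooth fiber. Proceed as before, with $8-k$ in place of $18-k$. The $\alpha_j$ have simple poles at the removed fiber, so this $M_T$ is cylindrical.

\medskip\noindent
\textbf{(II) $X$ is ALG or ALG$^*$.}
Let $\alpha$ be as in Lemma~\ref{l:sf}, and put
\[
f=\frac1{1-\lambda u}.
\]
The form $f\Omega$ has its pole along the smooth fiber $u=1/\lambda$, and is symplectic near $D$. As a neck we use $\bw^{\sfl}[f\alpha]$ over $\{|u|>T\}\setminus\{1/\lambda\}$. It has a cylindrical end at $u=1/\lambda$.

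Two semi-flat triples over an annulus, with the same monodromy $B$, differ by an exact triple when $B-1$ is invertible. Indeed, the forms $\omega_1$ differ by a $2$-form on the annulus, and
\begin{equation}\label{e:exact}
\sum(\alpha_j'-\alpha_j)\wedge d\xi_j=d\Big(\sum g_j\,d\xi_j\Big),\qquad dg_j=\alpha'_j-\alpha_j .
\end{equation}
The constants of integration which make $\sum g_j\,d\xi_j$ single-valued are found by inverting $B-1$. On the annuli used below, these integrations lose at most a power of $T$.

On $T\le|u|\le2T$ we have $|f-1|\le C\lambda T$. By \eqref{e:exact} and Lemma~\ref{l:sf}, we can join $X$ to the neck there on a negligible collar. It remains to fill in the neck at $u=\infty$.

Suppose that $X$ is ALG. For $\lambda|u|$ large, put
\[
W=\int_\infty^uf\,d(u^\beta)=\frac\beta{1-\beta}\,\lambda^{-1}u^{\beta-1}\big(1+O(|\lambda u|^{-1})\big).
\]
This identifies a neighborhood of $\infty$ with a ball of radius $c\lambda^{-\beta}$ about the vertex of the cone of angle $2\pi(1-\beta)$. Near $T\le|W|\le2T$ we have $|u|\ge1/\lambda$. So \eqref{e:perALG} gives $f\alpha_j=(c_j+O(\lambda^\delta))\,dW$ there. The data $(c_1,c_2)\,dW$ have the same monodromy and define a flat ALG model of angle $2\pi(1-\beta)$. By \eqref{e:exact}, the isotrivial ALG space of Remark~\ref{r:iso} can be joined to the neck on a negligible collar over $T\le|W|\le2T$.

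Suppose that $X$ is ALG$^*$. With $t=1/(\lambda u)$, formula \eqref{e:perstar} gives
\[
f\alpha_1=\lambda^{-1/2}\,\frac{k(\lambda t)}{1-t}\,t^{-1/2}dt,\qquad
\tau=\frac\nu{2\pi i}\log(\lambda t)+h(\lambda t).
\]
Put $w=\int_0^tf\alpha_1$. Then $\lambda w^2=4k(0)^2t+\cdots$ is a coordinate on a fixed disc about $t=0$, uniformly in $\lambda$. Hence $f\alpha$ has the twisted form \eqref{e:capdata}, with $n=2\nu$, $T'=\nu T/\pi$, and $H$ even and bounded. We attach the cap of Proposition~\ref{p:cap} with spaces of types $D_{\nu+4}$ and $D_0$.

In both cases $M_T$ is cylindrical.

\medskip\noindent
\textbf{(III) $X$ is ALH$^*$.}
We use a neck of the kind introduced in \cite{HSVZ}. Let $G$ be the Green function of $\TT^2\times\R$ for which $G+|x_3|/2A$ has mean zero on each torus and decays exponentially. Fix $b$ distinct points of $\TT^2$, let $p_1,\dots,p_b$ be these points at height $x_3=T$, and put
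\[
V=\frac b{2A}(x_3+T)+\sum_{j=1}^bG(x-p_j),\qquad x_3\ge T/2 .
\]
Up to terms exponentially small in $|x_3-T|$, this equals $bx_3/A$ below the poles and $bT/A$ above them. The periods of $*dV$ are integers, so $V$ defines a Gibbons--Hawking triple with a cylindrical end. Insert a Taub--NUT space at each pole by Lemma~\ref{l:ALF}.

On $T/2\le x_3\le T/2+1$, argue as in Proposition~\ref{p:cap}, using \eqref{e:mean} in the directions of $\TT^2$. The connection agrees with that of the model up to a negligible form and a flat connection. Since $b\ne0$, a translation of $\TT^2$ removes the flat connection. So $X$ can be joined to the neck on a negligible collar, and $M_T$ is cylindrical.

\medskip\noindent
\textbf{(IV) $X$ is ALH.}
The map $(s,\theta)\mapsto(2T-s,-\theta)$ preserves the flat triple on $\R\times\TT^3$. As in \cite{CCIII}, it joins two copies of $X$ on a negligible collar $|s-T|\le1$. This $M_T$ is closed.

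\medskip\noindent
\textbf{(V) $X$ is ALE with $b_2=k\le19$.}
The discriminant group of the root lattice $R=H_2(X;\Z)$ has at most two generators, and $2<22-k$. By \cite[Corollary 1.12.3]{Nik}, $R$ embeds primitively in the K3 lattice. Choose a generic positive $3$-plane in $R^\perp\otimes\R$. The lattice vectors orthogonal to it are exactly those of $R$. By \cite{KT}, it is the period of a hyperk\"ahler K3 orbifold whose only singular point is $\C^2/\Gamma$.

Multiply the orbifold triple by $T^2$. For $r\le cT$ it differs from the flat triple by an exact triple with a primitive of size $r^3T^{-2}$. Join $X$ to it on $T^{1/3}\le r\le2T^{1/3}$. On this collar the result differs from the flat triple by at most $CT^{-4/3}$, and so does each derivative. This $M_T$ is closed.

\section{Regularity scale and error estimate}

A triple is \emph{definite} if $\omega_i\wedge\omega_j=2Q_{ij}\dvol$ with $Q$ positive definite. We normalize the volume form by $\det Q=1$. There is then a unique metric $g$ with this volume form for which the $\omega_i$ are self-dual. A closed definite triple is hyperk\"ahler exactly when $Q=I$.

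\begin{definition}
A definite triple with $|Q-I|\le\frac12$ is \emph{$(\kappa,\Lambda)$-regular} if every point is the center of an embedded Euclidean unit ball in which the coefficients of $\kappa^{-2}\bw$ have $C^5$ norm at most $\Lambda$ and $\kappa^{-2}g\ge\Lambda^{-1}g_{\R^4}$. For a tensor $F$ we put
\[
\|F\|_\kappa^2=\sum_{j=0}^3\kappa^{2j-4}\int|\nabla^jF|^2\dvol .
\]
\end{definition}

Thus $\|\cdot\|_\kappa$ is the Sobolev norm $H^3$ after rescaling $\kappa$ to $1$. A regular triple has a complete metric, and remains regular when $\kappa$ is decreased.

\begin{proposition}\label{p:error}
Put $\kappa=T^{-1/2}$ in constructions \textup{(I)--(III)}, and $\kappa=1$ in \textup{(IV)} and \textup{(V)}. For large $T$, the triple $\bw_T$ is $(\kappa,\Lambda)$-regular with $\Lambda$ independent of $T$, and $\|Q-I\|_\kappa\to0$.
\end{proposition}

\begin{proof}
Suppose that $V$ is positive and harmonic on an embedded ball of radius $c/V(x)$ about $x$. Rescale \eqref{e:GH} by $V(x)$. By Harnack's inequality, the new potential is bounded above and below on a ball of fixed radius, with bounded derivatives. In radial gauge the connection is bounded in the same way. So the triple is regular over $x$ at scale $V(x)^{-1/2}$, and hence at scale $T^{-1/2}$ if $V(x)\le CT$.

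This applies to the Gibbons--Hawking regions of the caps and of (III). There $V\asymp T$, and the poles are at distance at least $cT^{-1/2}$.

By \eqref{e:sfGH}, it also applies to a semi-flat region, provided that $c\le\Ima\tau\le CT$ and that each point of the base is the center of an embedded $w$-disc of radius $c$. In (I), this follows from \eqref{e:Kod} near the singular fibers. Elsewhere it holds because a fixed compact or asymptotically cylindrical base has been dilated.

In (II), the bounds on $\Ima\tau$ follow from \eqref{e:perALG} and \eqref{e:perstar}, since $\log|u|\le CT$ on the part of the neck that we keep. Set $\beta=\frac12$ in the ALG$^*$ case. Then $|f\alpha_1|\asymp|u|^{\beta-1}|1-\lambda u|^{-1}|du|$. The disc about $u$ of radius $c\min(|u|,|u-1/\lambda|)$ therefore has $w$-radius comparable to $|u|^\beta/(1+\lambda|u|)$. This is at least $cT^\beta$ on that part of the neck.

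The ALE, ALF, ALG and ALH pieces come from fixed spaces of bounded geometry, and the triples of the ALF pieces are multiplied by $1/T'\asymp\kappa^2$. Outside fixed compact sets, the ALG$^*$ and ALH$^*$ pieces differ by rapid terms from triples of the kind just treated. In (V), the dilated orbifold is regular at scale $1$ on $r\ge1$. Finally, on each collar the triple is a small perturbation of a regular one. This proves regularity.

We have $Q=I$ outside a bounded number of collars. A negligible collar has volume at most a power of $T$, so its contribution to $\|Q-I\|_\kappa$ tends to zero. A collar from Lemma~\ref{l:ALF} has rescaled volume at most $CT^{3/2}$, so it contributes at most $CT^{-3/2}T^{3/4}$. The collar in (V) has volume at most $CT^{4/3}$, so it contributes at most $CT^{-4/3}T^{2/3}$.
\end{proof}

\section{Perturbation to hyperk\"ahler triples}

\begin{theorem}\label{t:perturb}
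For each $\Lambda$ there are $\epsilon,C>0$ with the following property. Let $\bw$ be a smooth closed $(\kappa,\Lambda)$-regular triple on a $4$-manifold, compact or not, with $\|Q-I\|_\kappa\le\epsilon$. Then there is a smooth closed triple $\boldsymbol\theta$ such that $\bw+\boldsymbol\theta$ is hyperk\"ahler and
\[
\sup|\boldsymbol\theta|+\|\boldsymbol\theta\|_\kappa\le C\|Q-I\|_\kappa .
\]
Moreover, if $Q=I$ on an open set $U$ and $U'\Subset U$, then $\|\boldsymbol\theta\|_{C^k(U')}\le C_k\sup|\boldsymbol\theta|$, where $C_k$ depends only on $k$, $U'$ and $(U,\bw)$.
\end{theorem}

\begin{proof}
Rescale so that $\kappa=1$. By regularity, there is a cover by balls of a fixed radius whose doubles lie in charts and have bounded overlap. Summing local inequalities shows that $H^3$ embeds in $C^0$ and is closed under products, with constants depending only on $\Lambda$.

\emph{The linear operator.} We have the orthogonal decomposition
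\[
L^2\Lambda^2=\mathcal H\oplus\overline{dC_c^\infty}\oplus\overline{d^*C_c^\infty},
\]
where $\mathcal H$ consists of the closed and co-closed forms. The Hodge star preserves $\mathcal H$ and exchanges the other two summands. A self-dual form therefore decomposes as $\psi=h+e+{*e}$ with $e\in\overline{dC_c^\infty}$. Put
\[
\mathcal B\psi=e-{*e}.
\]
Then $\mathcal B\psi$ is anti-self-dual, $\psi+\mathcal B\psi=h+2e$ is closed, and
\begin{equation}\label{e:L2}
\|\mathcal B\psi\|_{L^2}^2=2\|e\|^2_{L^2}\le\|\psi\|_{L^2}^2 .
\end{equation}
For an anti-self-dual form $\gamma$ we have $d^*\gamma=\pm{*d\gamma}$. The interior estimate for $d+d^*$, summed over the cover, thus gives
\[
\|\gamma\|_{H^3}\le C\big(\|d\gamma\|_{H^2}+\|\gamma\|_{L^2}\big).
\]
Since $d\mathcal B\psi=-d\psi$, it follows from \eqref{e:L2} that $\|\mathcal B\psi\|_{H^3}\le C(\Lambda)\|\psi\|_{H^3}$. We never estimate a primitive of $e$, so no spectral gap is needed.

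\emph{The nonlinear equation.} Let $P\in H^3$ take values in the symmetric $3\times3$ matrices. Put
\[
\psi_i=\sum_jP_{ij}\omega_j,\qquad\gamma_i=\mathcal B\psi_i,\qquad\theta_i=\psi_i+\gamma_i,
\]
and define $S(P)$ by $\gamma_i\wedge\gamma_j=-2S(P)_{ij}\dvol$. The triple $\bw+\boldsymbol\theta$ is closed. It is hyperk\"ahler if
\begin{equation}\label{e:alg}
(I+P)Q(I+P)-S(P)=I .
\end{equation}
With $E=Q-I$, this says that $P$ is a fixed point of
\[
\mathcal F(P)=-\tfrac12\big(E+PE+EP+PQP-S(P)\big).
\]
The map $S$ is a bounded quadratic map of $H^3$. Hence, in the norm of $H^3$,
\[
\|\mathcal F(0)\|=\tfrac12\|E\|,\qquad
\|\mathcal F(P)-\mathcal F(P')\|\le C\big(\|E\|+\|P\|+\|P'\|\big)\|P-P'\| .
\]
For small $\epsilon$, the map $\mathcal F$ is a contraction of the ball of radius $\|E\|$. Its fixed point gives $\boldsymbol\theta$ with the stated bound.

\emph{Regularity.} Equation \eqref{e:alg} determines the small matrix $P$ pointwise as a smooth function $\mathcal P(x,\gamma)$, with $|\partial_\gamma\mathcal P|\le C|\gamma|$. So $\gamma$ solves the first order system
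\[
d\gamma+d\big(\mathcal P(x,\gamma)\bw\big)=0 .
\]
Its symbol is a small perturbation of the injective symbol of $d$ on anti-self-dual forms. Since $\gamma$ is continuous and lies in $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$, elliptic regularity shows that it is smooth. Where $Q=I$ we have $|\mathcal P|\le C|\gamma|^2$. The interior $W^{1,p}$ estimate then absorbs the nonlinear term, and Schauder estimates give the last assertion.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Existence of the degenerations}
Let $(M_T,\bw_T)$ be one of the families of Section~\ref{ss:close}. By Proposition~\ref{p:error} and Theorem~\ref{t:perturb}, for large $T$ there is a hyperk\"ahler triple $\bw_T+\boldsymbol\theta_T$ with $\sup|\boldsymbol\theta_T|\to0$. Rescale it so that $\bw_T=\bw^X$ on the region coming from $X$. This does not change $\sup|\boldsymbol\theta_T|$. By the last part of Theorem~\ref{t:perturb}, the triples converge to $\bw^X$ in $C^\infty_{\mathrm{loc}}(X)$. In particular, they are not flat.

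If $M_T$ is closed, it is a compact non-flat hyperk\"ahler $4$-manifold, and hence a K3 surface.

If $M_T$ is cylindrical, the metric of $\bw_T$ has linear volume growth and curvature in $L^2$. The new metric differs from it by a uniformly small tensor in $H^3$. So it is complete and has the same two properties. By Theorem~\ref{t:ends}, it is ALH.

Constructions (I)--(III) thus prove the existence statements of Theorem~\ref{t:ALH}. Constructions (I), (IV) and (V) prove those of Theorem~\ref{t:K3} for ALF, ALH and ALE spaces. The other three types are limits of ALH spaces, and therefore also of K3 surfaces.

\subsection{The obstructions}
If $X$ is a limit of $M_j$, then a compact core of $X$ embeds in $M_j$ for large $j$, preserving orientation. If $X$ is ALE or ALF, this gives a negative definite subspace of $H_2(M_j;\R)$ of dimension $b_2(X)$.

The intersection form on the complement of a smooth fiber $F$ in a rational elliptic surface factors through $F^\perp/F$, which has rank $8$. This completes the proof of Theorem~\ref{t:ALH}.

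The K3 lattice $L$ has signature $(3,19)$, so an ALE or ALF limit of K3 surfaces has $b_2\le19$. For the remaining case we use the Torelli theorem in the following form \cite{KT,And}; see also \cite[Chapter 6]{OO}. The hyperk\"ahler K3 orbifolds of unit diameter are parametrized by their periods in
\[
\mathcal D=O(L)\backslash O(3,19)/\big(O(3)\times O(19)\big),
\]
continuously for the Gromov--Hausdorff topology. In particular, $\Vol/\diam^4$ has a positive lower bound over each compact subset of $\mathcal D$.

\begin{proposition}
If a gravitational instanton $X$ is a limit of K3 surfaces and $H_2(X;\R)$ contains a negative definite subspace of dimension $19$, then $X$ has Euclidean volume growth.
\end{proposition}

\begin{proof}
Choose integral cycles $c_1,\dots,c_{19}$ in $X$ spanning a negative definite subspace, and regard them as cycles in the K3 surfaces $(M_j,\bw_j)$. The Hodge norm of a class $c\in H_2(M_j;\R)$ is given by
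\[
|c|_j^2=\frac1{\Vol(M_j)}\sum_{a=1}^3\Big(\int_c\omega_{j,a}\Big)^2-c\cdot c,
\]
and $|c\cdot c'|\le|c|_j|c'|_j$. The periods of the $c_i$ converge, and $\Vol(M_j)\to\infty$. So the norms $|c_i|_j$ are bounded.

Suppose that along a subsequence there are nonzero integral classes $e_j$ with $|e_j|_j\to0$. The integers $e_j\cdot e_j$ and $e_j\cdot c_i$ then vanish for large $j$. This is impossible, because the orthogonal complement of the $c_i$ is positive definite.

By Mahler's compactness criterion, the periods of $M_j$ therefore stay in a compact subset of $\mathcal D$. Hence $\Vol(M_j)\ge v\diam(M_j)^4$ for some $v>0$. The Bishop--Gromov inequality gives $\Vol B_\rho\ge v\rho^4$ for every ball in $M_j$ with $\rho\le\diam(M_j)$. The diameters tend to infinity, so this bound holds for all balls in $X$.
\end{proof}

ALF spaces have cubic volume growth, so those with $b_2=19$ are not limits. This completes the proof of Theorem~\ref{t:K3}.

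\subsection{Proof of Corollary~\ref{c:K3}}
A limit of K3 surfaces has $\Rm\in L^2$ by Gauss--Bonnet. A complete hyperk\"ahler $4$-manifold with $b_2\le19$ has $\Rm\in L^2$ by \cite{Oz}. So in either direction we may assume that $X$ is flat or a gravitational instanton. Spaces of type ALG, ALG$^*$, ALH and ALH$^*$ have $b_2\le11$, so for gravitational instantons the corollary restates Theorem~\ref{t:K3}.

A flat $X$ is $\R^{4-k}\times\TT^k$ with $k\le3$. Every flat $\TT^3$ is the cross-section of an ALH space \cite{BM}. Moving the base point to infinity shows that $\R\times\TT^3$ is a limit, and the other flat spaces are limits of these. \qed

\subsection{Closing remarks}
The extreme cases of construction (I) account for the whole Euler characteristic. A $D_{18}$ space appears with one Atiyah--Hitchin space and four Taub--NUT spaces, giving $19+1+4=24$. An $A_{18}$ space appears with five Taub--NUT spaces, giving $19+5=24$.

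We have not determined the ALE limits of ALH spaces, nor the degenerations among the ALG, ALG$^*$ and ALH$^*$ families. For the latter, one would first need a version of Theorem~\ref{t:perturb} which allows the injectivity radius to tend to zero at infinity.

\end{document}
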